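\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{tcolorbox}
\tcbuselibrary{breakable}
\usepackage[colorlinks,citecolor=olive]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{observation}[lemma]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\rsp}{\mathsf{RSP}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\Draw}{\mathrm{Draw}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\algname}[1]{\underline{\textbf{#1}}}
\newenvironment{tbox}{\begin{tcolorbox}[breakable,arc=0pt,boxrule=1pt,colback=white]}{\end{tcolorbox}}

\title{Restricted Shortest Paths and Pareto Frontiers\\in Directed Graphs in $\Ot(m/\eps)$ Time}
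\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the restricted shortest paths problem, each edge of a directed graph has a length and a delay, and we seek shortest paths from a source subject to a delay bound $D$. The classical approximation schemes take $\Ot(mn/\eps)$ time.\footnote{The notation $\Ot(\cdot)$ hides factors polylogarithmic in $m$, in $1/\eps$, and in the weight bound $W$.} Ashvinkumar, Bernstein, and Karczmarz~\cite{ABK25} first improved the dependence on the size of the graph, and Ashvinkumar~\cite{Ash26} recently obtained $\Ot(m/\eps^9)$ time. Both results pay a higher power of $1/\eps$, and both approximate the length as well as the delay.

We show that the factor $n$ can be removed without either concession. For integer lengths at most $W$, we give a deterministic $O(m\log^5(mW)/\eps)$ time algorithm whose paths are no longer than the optimum and have delay at most $(1+\eps)D$. If the delays are also integers at most $W$, one more logarithmic factor suffices to approximate the \emph{entire} Pareto frontier of \emph{every} vertex, exactly in the criterion of our choice. On sparse graphs this matches the worst-case size of the output up to polylogarithmic factors.

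The main idea is a way of simplifying trade-off curves to $\Ot(1/\eps)$ pieces whose error does not grow with the number of times it is applied.
\end{abstract}

\tableofcontents

\section{Introduction}

A route is seldom judged by a single number: a cheap connection is of little use if it is too slow. The \emph{restricted shortest paths problem} ($\rsp$) is the basic model of this tension. The input is a directed graph $G=(V,E)$ with $n$ vertices and $m$ edges, non-negative edge \emph{lengths} $\ell$ and \emph{delays} $d$, a source $s$, and a threshold $D$. For each target $t$ we want $\dist(s,t,D)$, the least length of an $(s,t)$-path of delay at most $D$. As $D$ varies, these values trace the \emph{Pareto frontier} of $t$.

\paragraph{Complexity of exact $\rsp$.}
The problem is NP-hard~\cite{GJ79}. With integer delays, a dynamic program from 1966 solves it in $\Ot(mD)$ time~\cite{Jok66}. For unit delays this is the Bellman--Ford algorithm stopped after $D$ rounds. In effect, the dynamic program makes one pass over the graph for each delay value that it has to tell apart.

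\paragraph{Approximate $\rsp$.}
If an error of $\eps D$ is tolerated, only $1/\eps$ delay values need to be told apart, and one may hope for $1/\eps$ passes. We use the following standard terminology.

\begin{definition}
An $(s,t)$-path $P$ is \emph{$(\alpha,\beta)$-approximate} if $\ell(P)\le\alpha\cdot\dist(s,t,D)$ and $d(P)\le\beta D$. An algorithm is $(\alpha,\beta)$-approximate if it finds such paths whenever $\dist(s,t,D)$ is finite.
\end{definition}

The classical schemes~\cite{War87,Has92,LR01,GRKL01} round the weights and run the dynamic program. Rounding errors add up along a path, so the best of them need $n/\eps$ passes. Bernstein~\cite{Ber12} obtained almost-linear time for constant $\eps$ in undirected graphs. For directed graphs, the $mn$ barrier stood until the work of Ashvinkumar, Bernstein, and Karczmarz~\cite{ABK25}. They asked for near-linear time, and for any $o(mn)$ time algorithm that is exact in one criterion. Ashvinkumar~\cite{Ash26} answered the first question with a deterministic $(1+\eps,1+\eps)$-approximation in $\Ot(m/\eps^9)$ time, noting that the exponent was not optimized. See Table~\ref{tab:history}.

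\begin{table}[ht]
\centering
\begin{tabular}{llll}
\hline
Reference & Guarantee & Time, up to logarithms & Remarks\\
\hline
\cite{GRKL01} & $(1,1+\eps)$ & $mn/\eps$ & \\
\cite{LR01} & $(1+\eps,1)$ & $mn/\eps$ & one target\\
\cite{Ber12} & $(1+\eps,1+\eps)$ & $m(2/\eps)^{O(\sqrt{\log n}\log\log n)}$ & randomized, undirected\\
\cite{ABK25} & $(1+\eps,1+\eps)$ & $n^2/\eps^3$ or $mn^{3/5}/\eps^4$ & randomized\\
\cite{Ash26} & $(1+\eps,1+\eps)$ & $m/\eps^9$ & \\
This paper & $(1,1+\eps)$ or $(1+\eps,1)$ & $m/\eps$ & all thresholds at once\\
\hline
\end{tabular}
\caption{Approximation schemes for $\rsp$. The first three bounds do not depend on $W$. In the last row, the exact criterion has integer weights.}
\label{tab:history}
\end{table}

\subsection{Our Results}

We show that $\Ot(1/\eps)$ passes do suffice.

\begin{theorem}[Main result]\label{thm:main}
Let $G$ have integer lengths in $[0,W]$ and non-negative delays. Let $D>0$ and $\eps\in(0,1]$. In $O(m\log^5(mW)/\eps)$ deterministic time one can build a table that returns in constant time, for any $t\in V$ and $x\in[0,D]$, a value $\tilde\ell(t,x)$ with
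\[
\dist(s,t,x+\eps D)\;\le\;\tilde\ell(t,x)\;\le\;\dist(s,t,x).
\]
If the value is finite, an $(s,t)$-path of length at most $\tilde\ell(t,x)$ and delay at most $x+\eps D$ can be reported in $O(\log(mW))$ time per edge.
\end{theorem}

Taking $x=D$ gives a $(1,1+\eps)$-approximation. For integer delays and $\eps=1/(D+1)$ the answer is exact, and the time is $\Ot(mD)$. So a single bound covers the whole range from constant $\eps$ to exact computation, and any smaller exponent of $1/\eps$ would improve on the exact dynamic program itself.

Approximating the Pareto frontier is a classical problem in its own right~\cite{War87,PY00,TZ09,DY09}. We solve it for all targets together.

\begin{theorem}[All Pareto frontiers]\label{thm:pareto}
Let lengths and delays be integers in $[0,W]$. In $O(m\log^6(mW)/\eps)$ deterministic time one can list $O(\log(nW)/\eps)$ pairs $(x,y)$ for every target $t$, so that:
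\begin{itemize}
\item for each listed pair, some $(s,t)$-path has delay at most $x$ and length at most $y$;
\item for each $(s,t)$-path $P$, some listed pair has $x\le(1+\eps)d(P)$ and $y\le\ell(P)$.
\end{itemize}
Exchanging the two criteria gives a $(1+\eps,1)$-approximation for all targets and all thresholds.
\end{theorem}

For sparse graphs, no algorithm that writes out these lists is faster by more than polylogarithmic factors. Take a power of two $k\le1/\eps$ and a chain of $\log_2k$ pairs of parallel edges, where pair $i=0,1,\dots$ has weights $(2^i,0)$ and $(0,2^i)$. Attach $n$ leaves to its end by edges of weight $(0,0)$. Every leaf needs $k$ pairs, so the output can have size $\Omega(n/\eps)$.

Real lengths can be rounded at a cost that is only polylogarithmic in the precision. This improves on~\cite{ABK25,Ash26} in their own setting.

\begin{theorem}[Real lengths]\label{thm:real}
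For non-negative real lengths of aspect ratio $W$ and any $\eta,\eps\in(0,1]$, there is a deterministic $(1+\eta,1+\eps)$-approximate single-source algorithm running in $O(m\log^5(m/\eta)\log(nW)/\eps)$ time.
\end{theorem}

We do not claim a lower bound for a single target. The known conditional lower bounds~\cite{ABHS22,KP23} match Theorem~\ref{thm:main}, but they assume SETH and the min-plus convolution hypothesis, respectively. Refutations of both have recently been announced~\cite{Ope26,AV26}.

\subsection{Techniques and Organization}

\paragraph{Techniques.}
We replace each Pareto frontier by a polygonal curve with $\Ot(1/\eps)$ pieces and simplify it at every vertex. One simplification may use a polylogarithmic fraction of the whole error budget, and a path may undergo $n$ of them. The errors do not add up because each feature of a curve has one of logarithmically many ranks, and new features are created only next to features of smaller rank. The ranks come from the binary expansions of slopes. They run from coarse slopes to fine ones on convex parts of a curve, and in the opposite direction on concave parts.

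\paragraph{Related Work.}
Minimizing $\ell+\lambda d$ for a price $\lambda$, and the associated convex hull picture, go back to Lagrangian methods for $\rsp$~\cite{HZ80,MZ00}. Bounding error by a logarithmic rank is the principle behind merge-and-reduce summaries~\cite{AHV04}. There the rank measures how much data has been merged, which would not help here, since a vertex can be reached by exponentially many paths. Polygonal curves with slopes from a fixed set also appear in front tracking for conservation laws~\cite{Daf72}. Randomized rounding of delays was studied in~\cite{CSS08}, and~\cite{Ash26} measures both criteria with Poisson clocks. We use no probabilistic argument, and the proofs are self-contained.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} gives an informal overview. Section~\ref{sec:framework} reduces Theorem~\ref{thm:main} to the construction of certain curves. Sections~\ref{sec:marks} and~\ref{sec:segments} describe the two stages of that construction, and Section~\ref{sec:complete} completes the analysis. Section~\ref{sec:open} lists open problems. The appendices cover path reporting and derive Theorems~\ref{thm:pareto} and~\ref{thm:real}.

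\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs and Numbers.}
Parallel edges are allowed, and paths may repeat vertices. We assume $n\le m+1$ and $m,W\ge2$. The weights are rounded once at the start. After that, the algorithm of Theorem~\ref{thm:main} runs on a word RAM with $O(\log(mW/\eps))$-bit words. For an integer $\lambda>0$, let $\nu(\lambda)$ be the number of trailing zeros in its binary expansion, and let $\lambda^\flat=\lambda-2^{\nu(\lambda)}$. Put $\nu(0)=0^\flat=0$.

\paragraph{Points and Prices.}
A point $p=(x(p),y(p))$ has a delay coordinate $x(p)$ and a length coordinate, or \emph{height}, $y(p)$. For an edge $e$, let $p+e=(x(p)+d(e),y(p)+\ell(e))$. For a \emph{price} $\lambda\ge0$, put
\[
w_\lambda(p)=y(p)+\lambda x(p),\qquad w_\lambda(S)=\min_{p\in S}w_\lambda(p),\qquad w_\lambda(\emptyset)=\infty.
\]
We say that $p$ \emph{beats} $q$ at $\lambda$ if $w_\lambda(p)<w_\lambda(q)$. A line or segment has price $\lambda$ if its slope is $-\lambda$. Lower prices favor points on the right, a fact that we often use without comment.

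\begin{observation}\label{obs:mono}
If $\lambda<\sigma$ and $x(p)\le x(q)$, then $w_\lambda(q)-w_\lambda(p)\le w_\sigma(q)-w_\sigma(p)$. The inequality is strict if $x(p)<x(q)$.
\end{observation}

\paragraph{Curves.}
Fix $H=2^J$. A \emph{curve} is a continuous function on an interval with finitely many linear pieces, each on a line $w_\lambda=\gamma$ with integers $\gamma$ and $0\le\lambda\le H$. We identify a curve with its graph. Curves are non-increasing and take integer values at integers.

A \emph{corner} is a breakpoint where the price on the left exceeds the price on the right. A curve without corners is concave. A \emph{$\lambda$-valley} of value $\gamma$ is a closed interval in the interior of the domain, possibly a single point, over which $w_\lambda=\gamma$ along the curve, while $w_\lambda>\gamma$ immediately to its left and right. The valley \emph{contains} a point if that point lies on the curve over the interval.

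\begin{observation}\label{obs:min}
Let $F$ be the pointwise minimum of finitely many curves on a common domain. Every corner of $F$ is a corner of one of them. Every $\lambda$-valley of $F$ includes a $\lambda$-valley, of the same value, of one of them.
\end{observation}
\begin{proof}
Let $g$ attain the minimum at the corner, or at some point of the valley. At a corner, $g\ge F$ implies that $g$ has at least the price of $F$ on the left and at most the price of $F$ on the right. For a valley of value $\gamma$, we have $w_\lambda\ge\gamma$ along $g$ over the valley, with equality somewhere, and $w_\lambda>\gamma$ just outside it.
\end{proof}

\section{High-Level Overview}\label{sec:overview}

This section is informal and is not used in the proofs.

The frontier of a vertex is the pointwise minimum of translates of the frontiers of its in-neighbors. Cut the delay axis into \emph{cells} of width $r$, and suppose that we simplify this minimum to a few pieces per cell at every vertex. Each simplification moves the curve by about $r$. Worst-case rounding therefore needs $r\approx\eps D/n$. Unbiased rounding behaves like a random walk with $D/r$ steps of size $r$, so it has error $\sqrt{Dr}$ and needs $r\approx\eps^2D$. We want $r\approx\eps D$.

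We follow two rules. First, simplification only lowers a curve, so no path is ever lost. Second, a new feature is created only in a cell that already contains a feature of smaller rank. A feature of rank $j$ is then within about $j$ cells of a real path, however many edges it has crossed. The task is to define few ranks so that the rules always allow a simplification.

\paragraph{Concave Cells.}
Rank a piece by the number of trailing zeros of its price. If the curve is concave in a cell and has many pieces, we cut them off using lines with rounder prices. Each new line has larger rank than the piece that triggered it. The result is again concave, so no corner is created.

\paragraph{Convex Cells.}
Here we order prices the other way, with the roundest first. Taking minima never creates a $\lambda$-valley, so a valley can carry a reference point, its \emph{anchor}, without further error. Suppose that a cell contains valleys for two consecutive multiples of $2^i$. We replace everything between them by the intersection of the two supporting lines. The new corner is within one cell of an anchor, and it is a valley only for prices that are less round. So the rank again increases. Finally, all corners are ranked below all pieces. A cell with a corner may thus be redrawn as a convex hull.

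\paragraph{Cycles.}
Edges of small delay make the curves of different vertices depend on one another within a cell. We resolve this by two Dijkstra-like stages. Stage~1 finds the anchors, from round prices to fine ones. A vertex needs anchors only for prices at which the right end of its curve is not the minimizer, but this end is not yet known. It learns enough indirectly. If some point beats the left end and all anchors at price $\lambda$, then the minimum of $w_\lambda$ is not in a valley, so it is at the right end. Stage~2 then finds the pieces, ordered by the height at which their lines meet the right boundary of the cell. In this order a concave curve is discovered from right to left.

\paragraph{Integrality.}
To keep numbers short, we draw a hull edge using the two nearest integer prices. This bends the first rule by an amount that is negligible once lengths are scaled up. Two extra families of prices, just below and just above the integers, ensure that it creates no unaccounted corner at a cell boundary.

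\section{General Framework}\label{sec:framework}

\subsection{Reduction to Normalized Instances}

An instance is \emph{normalized}, with integer parameters $r,J\ge1$ and $H=2^J\ge m$, if $s$ has no incoming edge and reaches every vertex, all delays are integers at least $1$, and all lengths are integers at least $r+1$. The \emph{grid points} are $0,r,2r,\dots$, and a \emph{cell} is a closed interval between consecutive grid points. For real $x$ let
\[
f_v(x)=\min\bigl(H,\dist(s,v,x)\bigr).
\]
This function is non-increasing, and
\begin{equation}\label{eq:edge}
f_v(x+d(e))\le f_u(x)+\ell(e)\qquad\text{for every edge }e=uv.
\end{equation}
The body of the paper proves the following.

\begin{theorem}\label{thm:curves}
Given a normalized instance and an integer $N\ge1$, let $R=(2J+1)r$. With $O(mNJ^3)$ operations one can compute curves $g_v$ on $[0,Nr]$, with $O(J)$ pieces per cell, such that for every $v$:
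\begin{itemize}
\item Completeness: $g_v(x)\le\dist(s,v,x)+nr$ for all $x\in[0,Nr]$.
\item Soundness: if $(x,y)$ lies on a piece of $g_v$ of price $\lambda$, then $f_v(x+R)\le y+R(2\lambda+1)$.
\end{itemize}
\end{theorem}

The vertical error is proportional to the slope, so it can be exchanged for horizontal error. This is how we obtain exact lengths.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Delete the edges that enter $s$ or have delay above $D$. Then delete the unreachable vertices, whose answer is $\infty$. Let $r=n$, and let $J\ge1$ be the least integer with $2^J\ge\max(m,C(nW+1))$, where $C=5n^2J$. Then $J=O(\log(mW))$. Put
\[
T=4R(J+2),\quad \delta=\frac{\eps D}{2n+T+R},\quad \ell'(e)=C\ell(e)+n+1,\quad d'(e)=\floor{d(e)/\delta}+1.
\]
Apply Theorem~\ref{thm:curves} to $\ell',d'$, with the least $N$ such that $Nr\ge D/\delta+2n+T$. We have $N=O(J^2/\eps)$, so this takes $O(mJ^5/\eps)$ time.

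For a query $(t,x)$, let $x_0$ be the first grid point that is at least $x/\delta+n$. Let $y^*$ be the minimum of $y+R(2\lambda+1)$ over all pieces of $g_t$ on $[0,x_0+T]$, where $\lambda$ is the price of the piece and $y$ is its lowest height. Return $\floor{y^*/C}$ if $y^*<H$, and $\infty$ otherwise. Since $x_0+T$ is a grid point, the answers can be tabulated by prefix minima.

\underline{Lower bound}: Soundness gives $f_t(x_0+T+R)\le y^*$. If $y^*<H$, some path $P$ therefore has $\ell'(P)\le y^*$ and $d'(P)\le x/\delta+2n+T+R$. Hence $\ell(P)\le\floor{y^*/C}$ and $d(P)\le\delta d'(P)\le x+\eps D$.

\underline{Upper bound}: Split $[x_0,x_0+T]$ into $J+2$ intervals of width $4R$, and let $\lambda_i$ be the least price of $g_t$ on the $i$th. Some $i$ has $\lambda_{i+1}\le2\lambda_i$, since otherwise $\lambda_{J+2}\ge2^{J+1}-1>H$. The curve drops by at least $4R\lambda_i$ over the $i$th interval. Thus
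\[
y^*\le g_t(x_0)-4R\lambda_i+R(2\lambda_{i+1}+1)\le g_t(x_0)+R.
\]
Let $P$ be a simple path of delay at most $x$. It has $d'(P)\le x_0$ and $\ell'(P)<C\ell(P)+n^2$. By completeness,
\[
y^*<C\ell(P)+2n^2+R\le C(\ell(P)+1)\le H,
\]
so the answer is at most $\ell(P)$. Path reporting is explained in Appendix~\ref{sec:paths}.
\end{proof}

\subsection{Setup for Computing the Curves}

Set $g_s(x)=\max(0,-Hx)$ for all $x$. For $v\ne s$, define the \emph{incoming curve}
\[
F_v(x)=\min_{e=uv}\bigl(g_u(x-d(e))+\ell(e)\bigr).
\]
It is used in the analysis, but the algorithm never computes it. For $x\le0$ set $g_v(x)=h_v-Hx$, where $h_v$ is the distance from $s$ to $v$ under the weights $\ell+Hd$. Then $g_v=F_v$ on $(-\infty,0]$.

Vertices communicate by \emph{sending} segments and \emph{marks}. A mark is an integer point with a label called its \emph{stamp}, which is explained in Section~\ref{sec:marks}. When $u$ sends an object, the head of each edge $e$ leaving $u$ \emph{receives} its translate by $e$, with the same stamp. Pieces and received segments are always cut at grid points, and parts of zero length are dropped. Initially every vertex sends the rays defined above, and $s$ sends the mark $(0,0)$ with stamp $H/2$.

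We process the cells from left to right, one \emph{round} per cell. Before the round for $[a,b]$, every $g_v$ is a curve on $(-\infty,a]$, and the following hold there for all $v\ne s$.
\begin{enumerate}[({I}1)]
\item We have $g_v\le F_v+r$, and $g_v=F_v$ at grid points.
\item Everything that $v$ has sent lies on or above $g_v$. Every piece of $g_v$ is \emph{covered}, meaning that it is contained in the union of the segments that $v$ has sent on its line.
\item Every corner of $g_v$ left of $a$ is a mark of $v$. Just left of $a$, the price of $g_v$ is at most that of $F_v$.
\end{enumerate}
These hold for $a=0$. The source takes no part in the rounds. It always satisfies (I2), and its only corner is a mark.

Within a round, write $A_v=(a,g_v(a))$, and let $L_v$ be the line of the first piece of $F_v$ in the cell. Delays are at least $1$, so by (I2) this line can be read off the segments already received: among those starting at $A_v$, take one of highest price.

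\section{Stage 1: Choosing the Marks}\label{sec:marks}

Fix a round with cell $[a,b]$. Let $Q_v$ be the set of marks $p$ received by $v$ with $a<x(p)<b$. Let $M_v$ be the set of marks that $v$ itself creates in this range, and put $\Mh_v=M_v\cup\{A_v\}$. These sets grow during the stage.

\subsection{Test Prices and the Algorithm}

Let $\theta=1/(3r)$. The \emph{test prices} are listed below. Those of the last two rows are called \emph{fractional}.
\begin{center}
\begin{tabular}{llll}
\hline
$\lambda$ & level & $\lambda^-$ & $\lambda^+$\\
\hline
an integer, $0<\lambda<H$ & $J-\nu(\lambda)$ & $\lambda-2^{\nu(\lambda)}$ & $\lambda+2^{\nu(\lambda)}$\\
$k-\theta$ for an integer $1\le k\le H$ & $J+1$ & $k-1$ & $k$\\
$k+\theta$ for an integer $0\le k<H$ & $J+2$ & $k$ & $k+1-\theta$\\
\hline
\end{tabular}
\end{center}
Give $0$ and $H$ level $0$. Then $\lambda^-$ and $\lambda^+$ have smaller level than $\lambda$, and every other test price in $(\lambda^-,\lambda^+)$ has larger level. Order the test prices by increasing level and, within a level, by decreasing value. Call this order $\prec$. Its first element is $H/2$.

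A stamp is a test price. A mark is a \emph{$\lambda$-anchor} if its stamp is $\preceq\lambda$. For fractional $\lambda$, all marks created before step~2 of the current round, and their received copies, also count as $\lambda$-anchors. There are no $H$-anchors.

Each vertex keeps a number $\mu_v$ and ignores prices up to $\mu_v$. A pair $(v,p)$ is \emph{$\lambda$-admissible} if $\mu_v<\lambda$, the mark $p$ is a $\lambda$-anchor in $Q_v$, and
\begin{gather}
w_\lambda(p)\le w_\lambda(A_v)\quad\text{and}\quad w_\lambda(p)<w_\lambda(M_v),\label{eq:a1}\\
w_{\lambda^+}(p)\ge w_{\lambda^+}(\Mh_v).\label{eq:a2}
\end{gather}

\begin{tbox}
\algname{Stage 1}
\begin{enumerate}
\item For each $v\ne s$, set $M_v\gets\emptyset$ and $\mu_v\gets0$. If $v$ has received marks located at $A_v$, it makes $A_v$ a mark, with the earliest of their stamps, and sends it. This mark is not put in $M_v$.
\item For each test price $\lambda$ in the order $\prec$, while a $\lambda$-admissible pair exists, choose such a pair $(v,p)$ minimizing $w_\lambda(p)$ and do the following.
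\begin{enumerate}
\item Let $c$ be the rightmost minimizer of $w_{\lambda^+}$ in $\Mh_v$.
\item \emph{Accept} $p$: add it to $M_v$ with stamp $\lambda$, and set $\mu_v\gets\lambda^-$.
\item If $\lambda$ is an integer, take the line of price $\lambda^+$ through $c$ and the line of price $\lambda$ through $p$. Let them cross at $x=z$. Add to $M_v$ the points of their pointwise maximum at $x=\floor z$ and $x=\ceil z$, omitting $c$ and $p$. These marks are \emph{virtual}. Their stamp is the first price of the next level.
\item Send the new marks.
\end{enumerate}
\end{enumerate}
\end{tbox}

\emph{Phase $j$} is the part of step~2 that handles level $j$.

\subsection{Analysis}

\begin{lemma}\label{lem:accept}
Suppose that $v$ accepts $p$ at price $\lambda$. Let $S$ be the set $\Mh_v$ just before, and let $c$ be as in step~2(a).
\begin{enumerate}[(a)]
\item Every new mark $q$ has $x(c)<x(q)\le x(p)$. It satisfies $w_\sigma(q)\ge w_\sigma(c)$ for all $\sigma\ge\lambda^+$, and $w_\sigma(q)\ge w_\sigma(p)$ for all $\sigma\le\lambda$.
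\item The vertex $v$ accepts nothing else in this phase.
\item We have $w_{\lambda^-}(p)<w_{\lambda^-}(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\underline{(a)}: By \eqref{eq:a1} and $x(p)>a$, we have $p\notin S$. From $w_\lambda(p)\le w_\lambda(c)$ and $w_{\lambda^+}(p)\ge w_{\lambda^+}(c)$ we get $x(p)\ge x(c)$, and equality would force $p=c$. The same two inequalities show that $c$ and $p$ lie on the maximum of the two lines in step~2(c), with $x(c)\le z\le x(p)$. So every new mark lies in the stated range, with $w_{\lambda^+}(q)\ge w_{\lambda^+}(c)$ and $w_\lambda(q)\ge w_\lambda(p)$. Observation~\ref{obs:mono} gives the rest.

\underline{(b)}: The later prices of this level are smaller than the new value of $\mu_v$. Consider $\lambda$ itself. By (a), an acceptance leaves $w_{\lambda^+}(\Mh_v)$ unchanged, so it makes no existing pair admissible. The marks that it sends arrive with larger $w_\lambda$ than $p$. The values $w_\lambda$ of the chosen pairs are therefore non-decreasing, and a second acceptance at $v$ would violate \eqref{eq:a1}.

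\underline{(c)}: Call a price interval $[\alpha,\beta]$ \emph{narrow} if, in $\Mh_v$, some minimizer of $w_\alpha$ lies at most one unit to the right of some minimizer of $w_\beta$. By Observation~\ref{obs:mono}, subintervals of narrow intervals are narrow. We claim that at the start of phase $j$, the interval $[\sigma^-,\sigma^+]$ is narrow for every price $\sigma>\mu_v$ of level $j$.

For $j=1$ the set is a single point. Now let $\sigma'$ have level $j+1$ and exceed $\mu_v$ at the end of phase $j$. Its interval is one of the parts $[\sigma^-,\sigma]$ and $[\sigma,\sigma^+]$ for some $\sigma>\mu_v$ of level $j$. If $j=J+1$, it is the lower part. If $v$ accepted nothing in phase $j$, or accepted at a price below $\sigma$, then by (a) the old minimizers for $[\sigma^-,\sigma^+]$ are still minimizers. Otherwise $v$ accepted at $\sigma$. The lower part is then narrow because the accepted mark minimizes both $w_\sigma$ and $w_{\sigma^-}$, by (a) and by (c) for phase $j$. For $j\le J$ the upper part is narrow too, because the points at $\floor z$ and $\ceil z$ minimize $w_{\sigma^+}$ and $w_\sigma$, respectively.

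It remains to derive (c) in a phase from the claim for that phase. By (b), $S$ is the set at the start of the phase. So some minimizer $c'$ of $w_{\lambda^-}$ in $S$ has $x(c')\le x(c)+1\le x(p)$. Since $w_\lambda(p)\le w_\lambda(c')$ and $p\ne c'$, the point $p$ beats $c'$ at $\lambda^-$.
\end{proof}

In particular, a vertex creates $O(J)$ marks per round, and $A_v$ always minimizes $w_H$ in $\Mh_v$. Next we show that marks stay close to real paths.

\begin{lemma}\label{lem:marksound}
Every mark $p$ created or received by $v$ satisfies $f_v(x(p)+Jr)\le y(p)$.
\end{lemma}
\begin{proof}
We show by induction that a mark whose stamp has level $j$ satisfies
\[
f_v\bigl(x(p)+\min(j-1,J)\,r\bigr)\le y(p).
\]
This holds for the mark of the source, and \eqref{eq:edge} preserves it along edges. Step~1 keeps the stamp. Acceptance does not decrease $\min(j-1,J)$. A virtual mark created with $p$ in phase $j\le J$ has a stamp of level $j+1$. It lies at most $r$ to the left of $p$, and it is no lower than $p$ by Lemma~\ref{lem:accept}(a) with $\sigma=0$.
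\end{proof}

The following definition describes the prices for which a vertex may lack an anchor. We will see in Section~\ref{sec:complete} that it needs none there.

\begin{definition}
Let $\sigma$ be a test price or $H$. It is \emph{refuted} at $v$ if, at the end of Stage~1, some mark of $Q_v$ beats, at price $\sigma$, both $A_v$ and all $\sigma$-anchors in $Q_v$. Let $\rho_v$ be the largest refuted price, or $0$ if there is none.
\end{definition}

\begin{lemma}\label{lem:retain}
We always have $\mu_v\le\rho_v$. Moreover, let $\lambda>\rho_v$ be a test price, and let $p\in Q_v$ be a $\lambda$-anchor with $w_\lambda(p)\le w_\lambda(A_v)$. Once $\lambda$ has been processed, $M_v$ contains a $\lambda$-anchor $p'$ with $w_\lambda(p')\le w_\lambda(p)$.
\end{lemma}
\begin{proof}
All $\lambda$-anchors exist by the time $\lambda$ has been processed. We use induction along $\prec$. The induction hypothesis has the following consequence.
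\begin{quote}
Let $\sigma$ be $0$, $H$, or a price already processed. If some $q\in Q_v$ has $w_\sigma(q)<w_\sigma(\Mh_v)$, then $\sigma\le\rho_v$.
\end{quote}
Indeed, if $\sigma>\rho_v$, then every $\sigma$-anchor in $Q_v$ has $w_\sigma\ge w_\sigma(\Mh_v)$. So $q$ refutes $\sigma$, which is a contradiction.

If $v$ accepts at $\lambda$, this consequence and Lemma~\ref{lem:accept}(c) give $\mu_v=\lambda^-\le\rho_v$. Now take $\lambda$ and $p$ as in the statement, at the moment when $\lambda$ has been processed. We have $\mu_v<\lambda$, and \eqref{eq:a2} holds because $\lambda^+>\rho_v$. The pair $(v,p)$ is not admissible, so $w_\lambda(M_v)\le w_\lambda(p)$. If $v$ accepted at $\lambda$, the accepted mark is a $\lambda$-anchor attaining $w_\lambda(M_v)$. Otherwise $\mu_v<\lambda$ shows that $v$ has not accepted in this phase, and then all of $M_v$ consists of $\lambda$-anchors.
\end{proof}

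\begin{lemma}\label{lem:time1}
Over $N$ rounds, Stage~1 takes $O(mNJ^3)$ operations.
\end{lemma}
\begin{proof}
We do not enumerate the prices. In a phase, the state of $v$ is constant until its only acceptance. For $p\in Q_v$, the prices satisfying \eqref{eq:a1} form an interval, which takes $O(J)$ time to compute. If it contains two prices $\lambda_1<\lambda_2$ of the current level, then $p$ beats all of $\Mh_v$ at $\lambda_1^+\in(\lambda_1,\lambda_2)$, so \eqref{eq:a2} fails for $\lambda_1$. Only the largest price $\lambda$ of this level in the interval can thus be admissible.

We examine each $p\in Q_v$ at the start of the phase, or on arrival. If the pair is $\lambda$-admissible and $\lambda$ has not been passed, we put it in a heap ordered lexicographically by $(-\lambda,w_\lambda(p))$. Pairs whose vertex has already accepted in this phase are discarded. In total $O(mNJ)$ marks are received. Each is examined in $J+2$ phases, at cost $O(J+\log m)=O(J)$ each.
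\end{proof}

\section{Stage 2: Drawing the Curves}\label{sec:segments}

After Stage~1, call $v\ne s$ \emph{young} in this cell if some mark of $Q_v$ has height at most $y(A_v)$, and \emph{old} otherwise. By \eqref{eq:a1}, an old vertex has $M_v=\emptyset$. A young vertex will draw a convex hull, and an old vertex will turn out to have a concave incoming curve.

The \emph{key} of a line $L$, or of a segment on it, is $L(b)$. Translation by an edge $e$ increases a key by at least $\ell(e)\ge r+1$.

\subsection{Hulls With Integer Prices}

Let $v$ be young, and let $y$ be an integer with
\begin{equation}\label{eq:range}
y(A_v)-Hr\le y\le w_0(\Mh_v).
\end{equation}
Let $K$ be the lower convex hull of $S=\Mh_v\cup\{(b,y)\}$. Its edges have prices in $[0,H]$, since $A_v$ minimizes $w_H$ in $S$ and $(b,y)$ minimizes $w_0$. Over a hull edge of price $\pi$, define $\Draw_v(y)$ as the minimum of the \emph{wedges}
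\[
x\mapsto y(q)+\max\bigl(\ceil\pi(x(q)-x),\ \floor\pi(x(q)-x)\bigr),
\]
where $q$ ranges over the points of $S$ in the $x$-range of that edge.

\begin{lemma}\label{lem:draw}
Let $g=\Draw_v(y)$.
\begin{enumerate}[(a)]
\item The function $g$ is a curve from $A_v$ to $(b,y)$ with $O(J)$ pieces. Its corners belong to $M_v$, and all points of $S$ lie on or above it. Over a hull edge of price $\pi$, its prices are $\floor\pi$ or $\ceil\pi$. We have $g\ge K$, with equality at the hull vertices.
\item For every integer $\lambda$, the value $w_\lambda$ along $g$ is first non-increasing and then non-decreasing.
\item Let $y'\le y$ also satisfy \eqref{eq:range}, with hull $K'$, and let $g'=\Draw_v(y')$. Then $g'\le g$, and $g'=g$ to the left of the last edge of $K'$. Over that edge, the pieces of $g'$ have keys at least $y'-r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each wedge lies on or above the line of its hull edge and passes through its own point $q$. Together with Observation~\ref{obs:min}, this gives (a). The hull edges with $\pi\ge\lambda$ come first, and $g$ has prices at least $\lambda$ over them. Over the remaining edges its prices are at most $\lambda$. This gives (b).

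For (c), let the last edge of $K'$ start at $c$ and have price $\pi'$. We have $K'\le K$, and the vertices of $K'$ up to $c$ are in $\Mh_v$. So the hulls have the same edges up to $c$, and the later edges of $K$ have prices at most $\pi'$. Over such an edge of price at most $\floor{\pi'}$, the hull $K$ lies on or above the wedge that $g'$ uses at the left end of this edge. Over an edge of price in $(\floor{\pi'},\pi']$, every wedge used by $g$ is also used by $g'$, except that the wedge at $(b,y)$ is lowered. Hence $g'\le g$. Finally, a piece of price $\lambda\le\ceil{\pi'}$ through a point on or above the last edge of $K'$, at delay $x$, has key at least $y'+(\pi'-\lambda)(b-x)\ge y'-r$.
\end{proof}

The \emph{deadline} of a young vertex is
\[
\Delta_v=\begin{cases}w_0(M_v)&\text{if some mark of $M_v$ lies on or below $L_v$,}\\ L_v(b)&\text{otherwise.}\end{cases}
\]
It satisfies \eqref{eq:range}. If $y\le\Delta_v$, some point of $S$ other than $A_v$ lies on or below $L_v$. Consequently,
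\begin{equation}\label{eq:leave}
\text{for $y\le\Delta_v$, the first piece of $\Draw_v(y)$ has at least the price of $L_v$.}
\end{equation}

\subsection{The Algorithm}

Stage~2 uses a priority queue of \emph{events}. There is an event $(v,L)$, with key $L(b)$, for every line $L$ on which $v$ has received a segment in the cell. This includes segments sent in earlier rounds. An old vertex $v$ collects lines, and $U_v$ denotes their pointwise minimum on $[a,b]$. Initially $U_v=\infty$.

\begin{tbox}
\algname{Stage 2}
\begin{enumerate}
\item Every young vertex $v$ sends the pieces of $\Draw_v(\Delta_v)$ and adds a deadline event with key $\Delta_v$.
\item Repeatedly remove an event of least key $\kappa$. Let $v$ be its vertex.
\begin{itemize}
\item \textbf{Young $v$.} The vertex acts only once. It does so at the first event that is either its deadline, or has $\kappa\ge y(A_v)-Hr$ and a received segment reaching $x=b$. It sets $B_v=(b,\kappa)$ and $g_v=\Draw_v(\kappa)$, and sends the pieces over the last hull edge.
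\item \textbf{Old $v$, event $(v,L)$.} The vertex acts if $L(a)\ge y(A_v)$ and the union of its received segments on $L$ in the cell has a connected component, with $x$-range $[x_1,x_2]$, such that
\[
L<U_v\text{ somewhere in }[x_1,x_2],\quad\text{and}\quad\bigl(x_2=b\text{ or }L(x_2)\ge U_v(x_2)\bigr).
\]
It then does the following, starting with $\lambda$ equal to the price of $L$.
\begin{enumerate}[(a)]
\item While $\lambda^\flat>0$ and $\kappa+r\lambda^\flat\ge y(A_v)$, set $\lambda\gets\lambda^\flat$.
\item Collect the line of price $\lambda$ through $(b,\kappa)$. Send it over $[a,b]$ if (a) changed $\lambda$, and over $[x_1,x_2]$ otherwise.
\item If $\lambda^\flat>0$, also collect the line of price $\lambda^\flat$ through $A_v$, and send it over $[a,b]$.
\end{enumerate}
\end{itemize}
\item Every old vertex outputs $U_v$ as its curve on the cell.
\end{enumerate}
\end{tbox}

The line in (b) is at most $L$ on the cell and passes on or above $A_v$. The line in (c) has key $y(A_v)-r\lambda^\flat>\kappa$. With Lemma~\ref{lem:draw}(c), everything sent during an event of key $\kappa$ has key at least $\kappa-r$, and so is received with key greater than $\kappa$. Thus events are removed in non-decreasing order of key. Each event $(v,L)$ is removed once, after all its segments have arrived.

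\subsection{Size and Soundness}

\begin{lemma}\label{lem:count}
An old vertex acts $O(J)$ times in a round.
\end{lemma}
\begin{proof}
Consider two consecutive actions, with keys $\kappa_1\le\kappa_2$ and with prices $\lambda_1,\lambda_2$ after step (a). The line $L$ of the second event is somewhere below the line of price $\lambda_1$ and key $\kappa_1$. So it has smaller price, and $\lambda_2<\lambda_1$.

Suppose that $\lambda_1^\flat>0$. Then $L$ is also somewhere below the line of price $\lambda_1^\flat$ through $A_v$, although $L(a)\ge y(A_v)$. Hence $\kappa_2+r\lambda_1^\flat<y(A_v)\le\kappa_2+r\lambda_2$, and $\lambda_1^\flat<\lambda_2<\lambda_1$. It follows that $\nu(\lambda_2)<\nu(\lambda_1)$ and $\lambda_2^\flat>0$. So there are at most $J+2$ actions whose price is zero or a power of two, followed by at most $J$ others.
\end{proof}

Let $\phi(\lambda)$ be the least power of two greater than $\lambda$, with $\phi(0)=1$. Then $\lambda+1\le\phi(\lambda)\le2\lambda+1$. The next lemma is the reason why errors do not accumulate.

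\begin{lemma}\label{lem:sound}
If $(x,y)$ lies on a segment of price $\lambda$ sent or received by $v$, then
\[
f_v(x+\tau r)\le y+\tau r\,\phi(\lambda),\qquad\text{where }\tau=J+1+\nu(\lambda).
\]
\end{lemma}
\begin{proof}
The inequality becomes weaker as $\tau$ grows, and \eqref{eq:edge} preserves it along edges. We use induction on the time of sending.

\underline{Initial rays}: On a ray of price $H$ we have $y\ge0$, and $f_v\le H$ suffices. On the horizontal ray of the source, $f_s=0$.

\underline{Young vertices}: Let the point lie over a hull edge of price $\pi$, so that $\pi<\lambda+1\le\phi(\lambda)$. Some mark $q\in M_v\cup Q_v$ is no higher than the left end of this edge. Indeed, that end is either a mark or $A_v$, and $v$ is young. So $y\ge y(q)-r\pi$ and $x\ge x(q)-r$. Lemma~\ref{lem:marksound} gives
\[
f_v(x+(J+1)r)\le f_v(x(q)+Jr)\le y(q)\le y+r\phi(\lambda).
\]

\underline{Old vertices}: A segment sent in (b) with unchanged price is a union of received segments of that price. Any other segment has a price $\lambda>0$ obtained from the price $\lambda_0$ of the event by clearing at least one low bit. Thus $\nu(\lambda)>\nu(\lambda_0)$ and $\phi(\lambda)=\phi(\lambda_0)$. Take a point $(x_0,y_0)$ on a received segment of the event. The new segment has key at least $\kappa$, so $y\ge\kappa\ge y_0-r\lambda_0$. Also $x\ge x_0-r$. With $\tau_0=J+1+\nu(\lambda_0)$,
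\[
f_v(x+(\tau_0+1)r)\le f_v(x_0+\tau_0r)\le y_0+\tau_0r\phi(\lambda)\le y+(\tau_0+1)r\phi(\lambda).\qedhere
\]
\end{proof}

\section{Verifying the Invariants}\label{sec:complete}

It remains to show that a round restores (I1)--(I3). For an old vertex we \emph{define} $g_v=\min(U_v,F_v)$ on the cell, using the final $U_v$. This is not circular, because $F_v(x)$ depends only on values at delays at most $x-1$. The resulting functions are curves, since $U_v(a)\ge F_v(a)$. We will prove that $g_v=U_v$, so that $g_v$ is what the algorithm outputs.

By Lemma~\ref{lem:draw} and this definition, everything sent by $v$ lies on or above $g_v$. Hence \emph{everything received by $v$ lies on or above $F_v$}. We use both facts throughout the section.

\subsection{Old Vertices}

\begin{lemma}\label{lem:corners}
Every corner of $g_v$ left of $b$ is a mark of $v$. If $v$ is old, then $F_v$ is concave on the cell.
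\end{lemma}
\begin{proof}
We treat the corners of all vertices from left to right. Let $x\in[a,b)$. By Observation~\ref{obs:min} and induction, a corner of $F_v$ at $x$ is a received mark. If $x>a$, it belongs to $Q_v$ and has height at most $y(A_v)$, so $v$ is young. Thus for old $v$, neither $F_v$ nor $g_v$ has a corner at $x>a$. For young $v$, corners at $x>a$ are marks by Lemma~\ref{lem:draw}(a).

Let $x=a$. Just right of $a$, the price of $g_v$ is at least that of $F_v$. This follows from \eqref{eq:leave} for young $v$, and from $g_v\le F_v$ for old $v$. Just left of $a$, the opposite inequality holds by (I3). So a corner of $g_v$ at $a$ is a corner of $F_v$, and step~1 of Stage~1 made it a mark of $v$.
\end{proof}

\begin{lemma}\label{lem:old}
All pieces of all curves $g_v$ are covered. If $v$ is old, then $g_v=U_v\le F_v$ on the cell and $g_v(b)=F_v(b)$. If $v$ is young, then $y(B_v)=\min(\Delta_v,F_v(b))$.
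\end{lemma}
\begin{proof}
Pieces of young vertices are covered by Lemma~\ref{lem:draw}(c), and pieces left of $a$ by (I2). For old vertices we use induction on the key $\kappa$ of the piece.

Fix an old vertex $v$. Let $\Lambda_1,\Lambda_2,\dots$ be the lines of the pieces of $F_v$ in the cell from right to left, and let $X_1,X_2,\dots$ be the $x$-ranges of these pieces. Their keys increase strictly, by concavity. Those of key at most $\kappa$ are made of translates of pieces of key less than $\kappa$, so they are covered by received segments. We claim that for each of them,
\begin{equation}\label{eq:sweep}
\text{after the event $(v,\Lambda_i)$, we have $U_v\le F_v$ on $X_1\cup\dots\cup X_i$.}
\end{equation}
Use induction on $i$, and suppose that $\Lambda_i<U_v$ somewhere in $X_i$ when the event occurs. Let $[x_1,x_2]\supseteq X_i$ be the range of the corresponding component. If $x_2<b$, then $x_2\in X_1\cup\dots\cup X_{i-1}$, and so $U_v(x_2)\le F_v(x_2)\le\Lambda_i(x_2)$. Concavity also gives $\Lambda_i(a)\ge y(A_v)$. Hence $v$ acts and collects a line that is at most $\Lambda_i$ on the cell. This proves \eqref{eq:sweep}.

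Now let a piece of $g_v$ lie on a line $L$ of key $\kappa$. This line was collected, since otherwise $L=F_v<U_v$ on part of the piece, contrary to \eqref{eq:sweep}. If $L$ was sent over $[a,b]$, the piece is covered. Otherwise it was sent over $[x_1,x_2]$ at the event $(v,L)$. Let $U$ denote $U_v$ just before this event. We show that $g_v<L$ in the cell outside $[x_1,x_2]$.

\underline{Right of $x_2$}: If $x_2<b$, then $L-U$ is convex, negative somewhere left of $x_2$, and non-negative at $x_2$. So it is positive beyond $x_2$.

\underline{Left of $x_1$}: Choose $x_0\in(x_1,x_2)$ in the interior of some $X_i$, with $L(x_0)<U(x_0)$. Then $\Lambda_i(x_0)=F_v(x_0)\le L(x_0)<U(x_0)$. By \eqref{eq:sweep}, the key of $\Lambda_i$ is not less than $\kappa$. If $\Lambda_i\ne L$, it follows that $F_v\le\Lambda_i<L$ on $[a,x_0)$. If $\Lambda_i=L$, then $X_i\subseteq[x_1,x_2]$, and concavity gives $F_v<L$ on $[a,x_1)$.

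So all pieces are covered, and \eqref{eq:sweep} yields $U_v\le F_v$ on the whole cell. The first action of $v$ has $x_2=b$, so its key is at least $F_v(b)$. No collected line has a smaller key. Hence $U_v(b)=F_v(b)$.

Finally, let $v$ be young. The least key of a received segment reaching $x=b$ is $F_v(b)$, and this is at least $y(A_v)-Hr$. So $v$ acts at key $\min(\Delta_v,F_v(b))$.
\end{proof}

\subsection{Every Valley Has an Anchor}

In the next lemma, the symbols $A_v,B_v,M_v,Q_v,\rho_v$ and the notion of a fractional anchor refer to the round of the cell under discussion. We write $Z_v$ for the point of $F_v$ at the right end of that cell. A cell is called young or old according to the status of $v$ in it. We know that $g_v=F_v$ at all grid points up to $a$, and that $g_v(b)\le F_v(b)$.

\begin{lemma}\label{lem:valley}
For every test price $\lambda$ and every $v\ne s$:
\begin{enumerate}[(a)]
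\item If $\lambda$ is an integer, every $\lambda$-valley of $g_v$ on $(-\infty,b]$ contains a $\lambda$-anchor created by $v$.
\item In every cell processed so far, the minimum of $w_\lambda$ along $F_v$ is attained at $A_v$, at $Z_v$, or at a $\lambda$-anchor in $Q_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (a) is clear for the source. Statement (b) is clear for the price $H$, at which $A_v$ is a minimizer. If (b) holds for $\rho_v$, or if $\rho_v=0$, then
\begin{equation}\label{eq:right}
\text{$Z_v$ minimizes $w_\sigma$ along $F_v$ in the cell, for every $\sigma\le\rho_v$.}
\end{equation}
For $\rho_v=0$ this is monotonicity of $F_v$. Otherwise the refuting mark lies on or above $F_v$, which rules out $A_v$ and the anchors as minimizers for $\rho_v$. Observation~\ref{obs:mono} then handles smaller prices.

We use induction on decreasing values of $\lambda$. We may therefore apply \eqref{eq:right} to any vertex and cell with $\rho_v>\lambda$.

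\medskip
\underline{Integer prices}: Here (b) follows from (a) by Observation~\ref{obs:min}. Suppose that (a) fails. Over all vertices, choose a $\lambda$-valley $I$ of some $g_v$ that has no anchor and has the least value $\gamma$. Then $I\subseteq[0,b)$. Translation by an edge strictly increases $w_\lambda$, so Observation~\ref{obs:min} and the choice of $\gamma$ give the following.
\begin{quote}
($*$) If the minimum of $w_\lambda$ along $F_v$ over a closed interval is at most $\gamma$, and is smaller than the values at both ends, then it is attained at a received $\lambda$-anchor.
\end{quote}

\emph{Step 1: in a young cell that meets $I$, no $\lambda$-anchor in $M_v$ or $Q_v$ has $w_\lambda\le\gamma$.}
By Lemma~\ref{lem:draw}(b), we have $w_\lambda\ge\gamma$ along $g_v$ in this cell, with equality exactly over $I$. Such an anchor in $M_v$ would thus be contained in $I$, which is excluded. Suppose that $p\in Q_v$ is such an anchor. Note that $w_\lambda(A_v)\ge\gamma$ and $w_\lambda(Z_v)\ge\gamma$.
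\begin{itemize}
\item If $\lambda>\rho_v$, Lemma~\ref{lem:retain} gives such an anchor in $M_v$.
\item If $\lambda<\rho_v$, then \eqref{eq:right} gives $w_{\rho_v}(Z_v)\le w_{\rho_v}(p)$. As $p$ is strictly left of $Z_v$, we get $w_\lambda(Z_v)<w_\lambda(p)\le\gamma$.
\item If $\lambda=\rho_v$, the refuting mark has $w_\lambda<w_\lambda(p)\le\gamma$. By ($*$), the minimum along $F_v$ in the cell is attained at an anchor in $Q_v$, and the refuting mark does not beat this anchor.
\end{itemize}
Each case is a contradiction.

\emph{Step 2: $F_v$ has a valley nearby.}
Enlarge $I$ slightly on both sides and add all young cells that meet $I$. Call the result $[x',x'']$. Along $g_v$ we have $w_\lambda>\gamma$ on $[x',x'']\setminus I$. Each of $x',x''$ is a grid point, is negative, or lies in an old cell. So $F_v\ge g_v$ there, and $w_\lambda>\gamma$ along $F_v$ at both ends.

We claim that $w_\lambda\le\gamma$ somewhere along $F_v$ in $[x',x'']$. This is clear if $I$ includes a grid point. Otherwise $I$ is interior to a cell. This cell is young, since a concave curve has no valley. The ends of $I$ are corners, so some mark of $M_v$ has $w_\lambda\le\gamma$. Let $q$ be the first such mark to be created. By Step~1 it is not a $\lambda$-anchor.

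Suppose that $q$ is virtual and was created at the price $\sigma$. As it is not a $\lambda$-anchor, the level of $\lambda$ is at most that of $\sigma$. So $\lambda\le\sigma$ or $\lambda\ge\sigma^+$. By Lemma~\ref{lem:accept}(a), an earlier point of $\Mh_v$ then has $w_\lambda\le\gamma$. This contradicts either the choice of $q$ or $w_\lambda(A_v)>\gamma$. So $q$ was accepted from $Q_v$, and it lies on or above $F_v$. The claim follows.

\emph{Step 3.} By ($*$), some received $\lambda$-anchor $p$ on $F_v$ has $x'<x(p)<x''$ and $w_\lambda(p)\le\gamma$. Like all received marks, it has $x(p)>0$. It is not interior to a young cell, by Step~1. It is not interior to an old cell, since a received mark on $F_v$ would make that cell young. So $x(p)$ is a grid point smaller than $b$. There $g_v=F_v$, hence $x(p)\in I$, and step~1 of Stage~1 made $p$ a $\lambda$-anchor of $v$. This contradicts the choice of $I$.

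\medskip
\underline{Fractional prices}: Fix a cell, and suppose that the minimum is not attained at its ends. It is then attained at a point $p+e$, where $e=uv$ and $p$ minimizes $w_\lambda$ along $g_u$ over the cell shifted left by $d(e)$. No piece has price $\lambda$, so $p$ is a corner, and $g_u$ leaves $p$ with price less than $\lambda$. By Lemma~\ref{lem:corners}, $p$ is a mark of $u$.

Suppose that it is not a $\lambda$-anchor. Earlier marks and virtual marks are anchors for all fractional prices. So $u$ accepted $p$ in the round of this cell, at a price $\sigma\succ\lambda$. Then $\lambda\ge\sigma^+$ or $\lambda<\sigma^-$.

If $\lambda\ge\sigma^+$, Lemma~\ref{lem:accept}(a) gives $c\in\Mh_u$ strictly left of $p$ with $w_\lambda(c)\le w_\lambda(p)$. Equality is impossible, because both points are integral and $0<\theta(x(p)-x(c))<1$. But $c$ lies on or above $g_u$ within the shifted cell, contrary to the choice of $p$.

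If $\lambda<\sigma^-$, put $k=\sigma^-$. This is an integer, and $k\le\rho_u$ by Lemma~\ref{lem:retain}. Since $p\in Q_u$, statement \eqref{eq:right} gives $w_k(B_u)\le w_k(Z_u)\le w_k(p)$. But $w_k$ increases along $g_u$ just after $p$, and by Lemma~\ref{lem:draw}(b) it never decreases afterwards in the cell. This is again a contradiction.
\end{proof}

\subsection{Young Vertices}

\begin{lemma}\label{lem:young}
If $v$ is young in the current cell, then $g_v(b)=F_v(b)$ and $g_v\le F_v+r$ on the cell. Just left of $b$, the price of $g_v$ is at most that of $F_v$.
\end{lemma}
\begin{proof}
Let $S=\Mh_v\cup\{Z_v\}$. If $\lambda$ is a test price, $0$, or $H$, then
\begin{equation}\label{eq:support}
w_\lambda(S)\le w_\lambda(q)\qquad\text{for every point $q$ of $F_v$ in the cell.}
\end{equation}
For $\lambda\le\rho_v$ this is \eqref{eq:right}. For $\lambda=H$ the point $A_v$ suffices. For the other prices, combine Lemmas~\ref{lem:valley}(b) and~\ref{lem:retain}.

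\underline{The right end}: Suppose that $B_v\ne Z_v$, so that $\Delta_v<F_v(b)$ by Lemma~\ref{lem:old}. Every mark of $M_v$ is at least as high as an accepted mark, and thus has height at least $F_v(b)$. The deadline must therefore come from the second case of its definition. So all points of $M_v\cup\{Z_v\}$ lie above $L_v$, by at least $1$. The price $k$ of $L_v$ is positive, since $L_v(b)<F_v(b)\le y(A_v)$. As $\theta r<1$, the point $A_v$ minimizes $w_{k-\theta}$ in $S$. But $F_v$ leaves $A_v$ along $L_v$, where $w_{k-\theta}$ decreases. This contradicts \eqref{eq:support}. Hence $B_v=Z_v$, and $g_v$ is drawn from the hull of $S$.

\underline{The last price}: Suppose that $F_v$ reaches $b$ with price $k$, and $g_v$ with a larger price. Then $k<H$, and the last hull edge has price greater than $k$. Its ends are integral, so its price is at least $k+1/r$. Thus $Z_v$ minimizes $w_{k+\theta}$ in $S$. But the points of $F_v$ just left of $b$ beat $Z_v$ at $k+\theta$, contrary to \eqref{eq:support}.

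\underline{The upper bound}: Let $x$ lie in the range of a hull edge of price $\pi$, and put $k=\ceil\pi$. Some hull vertex $c$, no further right than the start of this edge, minimizes $w_k$ in $S$. Between $x(c)$ and $x$, the prices of $g_v$ are at least $\floor\pi\ge k-1$. By \eqref{eq:support},
\[
g_v(x)+kx\le w_k(c)+r\le F_v(x)+kx+r.\qedhere
\]
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Lemmas~\ref{lem:corners}, \ref{lem:old} and~\ref{lem:young} restore (I1)--(I3) after every round. For an old vertex, the price condition in (I3) follows from $g_v\le F_v$ and $g_v(b)=F_v(b)$.

\underline{Completeness}: By (I1), $g_v(x)\le g_u(x-d(e))+\ell(e)+r$ for every edge $e=uv$. Apply this along a simple $(s,v)$-path of delay at most $x$, and use $g_s=0$ on $[0,\infty)$.

\underline{Soundness}: By (I2), every piece is covered by sent segments of the same price. Apply Lemma~\ref{lem:sound}, with $\tau\le2J+1$ and $\phi(\lambda)\le2\lambda+1$.

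\underline{Running Time}: The values $h_v$ take one run of Dijkstra's algorithm. Stage~1 is bounded in Lemma~\ref{lem:time1}. In Stage~2, a vertex sends $O(J)$ segments per round, by Lemmas~\ref{lem:draw} and~\ref{lem:count}. Each received copy overlaps at most two cells. The initial rays contribute $O(mN)$ further segments, so there are $O(mNJ)$ in all. Each costs $O(J)$ for queue operations, for forming components by sorting, and for comparison with the breakpoints of $U_v$. Computing $\Draw_v$ and maintaining $U_v$ take $O(J^3)$ time per vertex and round. The total is $O(mNJ^3)$.

All marks and all line coefficients are integers. An endpoint of a segment is a grid crossing or an intersection of two such lines, translated by an integer vector. Everything that $v$ sends in a round has height within $O(Hr)$ of $y(A_v)$, and $|y(A_v)|\le h_v+HNr$. With the parameters used for Theorem~\ref{thm:main}, all numbers therefore have $O(\log(mW/\eps))$ bits.
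\end{proof}

\section{Open Problems}\label{sec:open}

\begin{itemize}
\item With $k$ criteria, an approximate frontier has $\Ot(1/\eps^{k-1})$ points, and~\cite{Ash26} solves the constrained problem in $\Ot(m/\eps^{4k+1})$ time. Is $\Ot(m/\eps^{k-1})$ possible for every fixed $k$? Our ranks distinguish convex parts from concave ones, and surfaces also have saddles.
\item Can the dependence on $W$ be removed from Theorem~\ref{thm:main}, while keeping exact lengths and the linear dependence on $1/\eps$?
\item For a single threshold, the output size is no obstacle. Is there an $\Ot(m/\eps^{1-\delta})$ time algorithm for some $\delta>0$?
\end{itemize}

\appendix

\section{Returning Paths}\label{sec:paths}

Lemmas~\ref{lem:marksound} and~\ref{lem:sound} attach an inequality $f_v(X)\le Y$ to every mark and to every point of a segment. Apart from the initial objects, each inequality is derived from exactly one earlier inequality. The step either crosses an edge $e$, which adds $(d(e),\ell(e))$ to $(X,Y)$, or stays at a vertex and decreases neither $X$ nor $Y$. Only a constant number of consecutive steps stay at a vertex.

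Store with every object a pointer to the mark or point used in its proof. The exception is a segment that an old vertex sends with unchanged price. For it we store a sorted partition into parts of received segments, and we locate the relevant part by binary search in $O(J)$ time.

To answer a query, follow these pointers from the point that attains $y^*$ in the proof of Theorem~\ref{thm:main}. The chain ends at an initial object. If this were a ray of price $H$, we would have $Y\ge H$ there, and hence $y^*\ge H$. So for a finite answer the chain ends at the mark or the horizontal ray of $s$, with $X,Y\ge0$. The edges crossed form an $(s,t)$-path $P$ with $d'(P)\le x_0+T+R$ and $\ell'(P)\le y^*$, as required.

\section{Pareto Frontiers and Real Lengths}

Paths of zero delay are handled exactly by running Dijkstra's algorithm on the edges of zero delay. We may thus assume that all thresholds are positive.

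\begin{proof}[Proof of Theorem~\ref{thm:pareto}]
For every power of two $1\le D\le2nW$, apply Theorem~\ref{thm:main} with parameter $\eps/4$. Query $x=D$ and all multiples $x$ of $\eps D/4$ in $[0,D]$. List the pair $(x+\eps D/4,\tilde\ell(t,x))$ whenever the answer is finite. Every listed pair has a path as required. Conversely, let $P$ be a path of positive delay, which we may assume is simple. Choose $D$ with $D/2<d(P)\le D$, and take the first queried $x\ge d(P)$. Then $\tilde\ell(t,x)\le\ell(P)$ and $x+\eps D/4\le d(P)+\eps D/2\le(1+\eps)d(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Scale the lengths into $\{0\}\cup[1,W]$. For every power of two $1\le L\le2nW$, delete the edges longer than $L$ and round the other lengths up to multiples of $\eta L/(2n)$. In this unit they are integers of size $O(n/\eta)$, so Theorem~\ref{thm:main} takes $O(m\log^5(m/\eta)/\eps)$ time. For each target, return the best answer over all $L$, converted back to the original unit.

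Lengths were only rounded up, so the returned path has at most the reported length and has delay at most $(1+\eps)D$. If the optimum is zero, every run finds it. Otherwise it lies in $(L/2,L]$ for some $L$. In that run, rounding adds at most $\eta L/2$ to a simple optimal path, which is at most $\eta$ times the optimum.
\end{proof}

\end{document}
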